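\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\aut}{\mathfrak{aut}}
\newcommand{\alg}{\mathrm a}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
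\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\title[Uniform finiteness for CR mappings]{Uniform finiteness for CR mappings into spheres\\ and the number of locally rigid maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the global structure of spaces of CR maps in arbitrary codimension. We prove that the CR maps from a smooth minimal hypersurface into the unit sphere of $\C^{N'}$ form finitely many homotopy classes and include, up to automorphisms, only finitely many locally rigid maps. Both numbers are bounded in terms of $N'$ alone. We also prove finiteness of the locally rigid maps from a compact minimal real-analytic CR manifold into a real-algebraic manifold.
\end{abstract}

\maketitle

\section{Introduction}

Given a CR manifold $M$ and a real submanifold $M'\subset\C^{N'}$, write $\cH(M,M')$ for the space of CR maps from $M$ to $M'$. A group $G$ of pairs of automorphisms of $M$ and $M'$ acts on this space by
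\[(\varphi,\psi)\cdot H=\psi\circ H\circ\varphi^{-1}.\]
A map is \emph{locally rigid} if its orbit is open, that is, if it gives an isolated point of the moduli space $\cH(M,M')/G$. Already for spheres this space depends strongly on the codimension. The nonconstant maps $S^3\to S^5$ form four orbits (Faran \cite{Fa}), while the maps $S^3\to S^7$ have continuous moduli.

Della Sala, Lamel and Reiter \cite{dSLR} studied the moduli space near a given map. For real-analytic manifolds, and for classes of maps with a jet parametrization such as the finitely nondegenerate maps, they characterized local rigidity by infinitesimal deformations of higher order. This paper is about the corresponding global questions: how many isolated points, and how many components, can the moduli space have?

For maps between spheres, Forstneri\v c \cite{Fo} proved rationality with a bound on the degree, and D'Angelo and Lebl \cite{DL} deduced that there are finitely many homotopy classes. Zaitsev \cite{Za} proved algebraicity for minimal real-algebraic sources and algebraic targets without complex curves. For real-analytic sources, Mir and Zaitsev \cite{MZ} and Lamel, Mir and Rond \cite{LMR} obtained universal jet parametrizations of maps into spheres and into Nash sets, and derived finite jet determination from them. These are the closest earlier results known to us, and all of them require the source to be at least real-analytic.

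Our first main result is that for maps into a sphere both numbers are finite, with a bound that does not depend on the source. The conventions are fixed in Section~\ref{sec:prelim}.

\begin{theorem}\label{t:sphere}
For every $N'\ge2$ there is a constant $C=C(N')$ with the following property. Let $M$ be a connected minimal hypersurface, smooth or real-analytic, and let $G=G_1\times G_2$, where $G_1$ and $G_2$ are Lie groups acting on $M$ and $S^{2N'-1}$ by CR automorphisms. Then
\begin{itemize}
\item[(a)] the set of nonconstant maps in $\cH(M,S^{2N'-1})$ is the union of at most $C$ connected families, each with at most $C$ parameters;
\item[(b)] the locally rigid maps in $\cH(M,S^{2N'-1})$ form at most $C$ orbits of $G$.
\end{itemize}
\end{theorem}

The hypersurface may have any dimension and any topology, and it need not be compact. No nondegeneracy is required of the maps. In particular the theorem of D'Angelo and Lebl extends, with a uniform bound, from the ball to all smoothly bounded domains.

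\begin{corollary}\label{c:domains}
Let $D\subset\C^N$, $N\ge2$, be a bounded domain with smooth boundary. The proper holomorphic maps from $D$ to the unit ball of $\C^{N'}$ which are smooth up to the boundary fall into at most $C(N')$ classes under homotopy through such maps.
\end{corollary}

Our second main result allows sources of any CR codimension and general real-algebraic targets. Here the space of maps can be infinite dimensional.

\begin{theorem}\label{t:algebraic}
Let $M$ be a compact connected minimal real-analytic CR manifold, let $M'\subset\C^{N'}$ be a real-algebraic CR submanifold, and let $G=G_1\times G_2$ be a Lie group of automorphisms. If $M'$ is not compact, assume that the vector fields generating the action of $G_2$ on $M'$ are semialgebraic. Then
\begin{itemize}
\item[(a)] the locally rigid real-analytic CR maps $M\to M'$ form finitely many orbits of $G$;
\item[(b)] if $M'$ contains no complex curve, the real-analytic CR maps $M\to M'$ form finitely many connected finite dimensional families.
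\end{itemize}
\end{theorem}

Examples show that the uniform bound of Theorem~\ref{t:sphere} fails for the target $|z|^2+|w|^4=1$, and that Theorem~\ref{t:algebraic} fails for compact real-analytic targets.

The main tool is a parametrization of all maps by finitely many of them, which takes the place of the parametrization by jets. It comes from a bound on the number of algebraic relations between CR functions and their conjugates, proved with the method of differential forms of Ax \cite{Ax}. Transcendence degrees were applied to CR maps earlier by Coupet, Meylan and Sukhov \cite{CMS}. We obtain uniformity by working in an ultraproduct, in the manner of van den Dries and Schmidt \cite{vdDS}, so the constant $C(N')$ is not effective. The rigid maps are then counted with a version of Mather's lemma \cite{Ma}.

Section~\ref{sec:prelim} contains the notation and the counting argument. The parametrization is established in Section~\ref{sec:rational}. We prove Theorem~\ref{t:sphere} in Section~\ref{sec:spheres} and Theorem~\ref{t:algebraic} in Section~\ref{sec:algebraic}. The examples are in Section~\ref{sec:examples}.

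\section{Preliminaries}\label{sec:prelim}

\subsection{Spaces of maps and local rigidity}

Fix $\kappa\in\{\infty,\omega\}$. A \emph{CR manifold of codimension $d\geq 1$} is a connected $C^\kappa$ manifold $M$ with a CR structure that is locally $C^\kappa$-isomorphic to a generic submanifold of codimension $d$ of some $\C^N$. It is a \emph{hypersurface} if $d=1$. Let $\cO(M)$ be the ring of CR functions of class $C^\kappa$. The target $M'$ is a real-analytic CR submanifold of $\C^{N'}$, called \emph{real-algebraic} if it is the zero set of a real polynomial. We put
\[\cH(M,M')=\{H\in\cO(M)^{N'}:H(M)\subset M'\},\qquad \Sph=S^{2N'-1}.\]

A \emph{family} is a collection $(H_\lambda)_{\lambda\in\Gamma}$ in $\cH(M,M')$ such that $\Gamma$ is a connected real-analytic manifold and $(\lambda,x)\mapsto H_\lambda(x)$ is of class $C^\kappa$. We give $\cH(M,M')$ the topology of $C^\infty$ convergence on compact sets. If $\kappa=\omega$ and $M$ is compact, one may equally use the inductive limit topology of \cite{dSLR}. The proofs use only that families are continuous and that $G$ acts by homeomorphisms.

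Throughout, $G=G_1\times G_2$, where $G_1$ and $G_2$ are second countable Lie groups acting on $M$ and $M'$ by CR automorphisms. The actions are of class $C^\kappa$ and $C^\omega$, respectively. A map $H$ is \emph{locally rigid} if $G\cdot H$ is a neighborhood of $H$.

\subsection{CR geometry}

We refer to \cite{BERbook} for minimality and for finite type in the sense of Kohn and Bloom--Graham. By \emph{minimal} we mean minimal at every point. Only two consequences of minimality will be used.
\begin{itemize}
\item[(M1)] The zero set of a nonzero element of $\cO(M)$ is nowhere dense. In particular, $\cO(M)$ is an integral domain.
\item[(M2)] The points of finite type form a dense open set.
\end{itemize}
The first holds because the support of a CR function is a union of CR orbits \cite{Tr}, and $M$ is a single orbit. The second follows from the Frobenius theorem.

\begin{lemma}\label{l:generic}
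Given countably many smooth functions on $M$, there is a residual set of points $p$ such that every polynomial in these functions which is flat at $p$ vanishes near $p$.
\end{lemma}

\begin{proof}
It suffices to treat the linear combinations of finitely many functions $u_1,\dots,u_s$. Let $W_p\subset\C^s$ be the space of those $c$ for which $\sum c_ju_j$ is flat at $p$. Its dimension is upper semicontinuous, hence locally constant on a dense open set. On that set the $W_p$ form a smooth bundle. If $c$ is a smooth section, differentiating the identities $\sum c_j\partial^\alpha u_j=0$ shows that the first derivatives of $c$ are sections too. Thus $W_p$ is locally constant on that set.
\end{proof}

\subsection{Real-analytic geometry}

We call a set or a map \emph{definable} if it is globally subanalytic; see \cite{vdDM96}. Semialgebraic sets are definable. So are compact real-analytic manifolds, embedded in Euclidean space, and the real-analytic functions on them. Definable sets are closed under first order definitions. They admit finite cylindrical partitions into \emph{cells}, which are connected real-analytic submanifolds.

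We use Tamm's theorem with parameters \cite{vdDM94}: if $u(\lambda,x)$ is definable, there is an integer $j$ such that $u(\lambda,\cdot)$ is real-analytic on every open set on which it is of class $C^j$. In particular, the set where a definable function is analytic is definable.

A collection of semialgebraic sets has \emph{bounded complexity} if its members are described by boundedly many polynomials of bounded degree in boundedly many variables. First order definitions preserve this property, and such sets can be partitioned into boundedly many semialgebraic cells of bounded complexity \cite{BCR}.

\subsection{Infinitesimal deformations and orbits}

For $\xi$ in the Lie algebra $\fg=\fg_1\oplus\fg_2$ of $G$, put $\xi\cdot H=\frac d{ds}\big|_{s=0}\exp(s\xi)\cdot H$. As in \cite{dSLR}, $\aut(H)=\fg\cdot H$ is the space of trivial infinitesimal deformations of $H$. Part (i) of the next lemma is Mather's argument \cite[Lemma 3.1]{Ma}.

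\begin{lemma}\label{l:mather}
Let $(H_\lambda)_{\lambda\in\Gamma}$ be a family on which $\dim\aut(H_\lambda)$ is constant. Call $\lambda$ \emph{trivial} if $\partial_vH_\lambda\in\aut(H_\lambda)$ for all $v\in T_\lambda\Gamma$.
\begin{itemize}
\item[(i)] If every $\lambda$ is trivial, the family lies in one orbit.
\item[(ii)] If $H_\lambda$ is locally rigid, then $\lambda$ is trivial.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $H_t$ be the restriction of the family to a smooth curve. Since the dimension is constant, locally in $t$ we have $\dot H_t=\xi_t\cdot H_t$ with $\xi_t\in\fg$ smooth. If $g_t\in G$ solves $\dot g_tg_t^{-1}=\xi_t$, then $g_t^{-1}\cdot H_t$ is independent of $t$.

(ii) If $\lambda$ is not trivial, there is a curve through $\lambda$ along which $\dot H_t\notin\aut(H_t)$ for all small $t$. If $H_\lambda$ is also locally rigid, then $H_t=g_t\cdot H_\lambda$ for small $t$ and some $g_t\in G$. The uncountable set of pairs $(t,g_t)$ contains one of its accumulation points. Hence there are $t_j\to t$, $t_j\ne t$, and $\gamma_j\in G$ tending to the identity, such that $H_{t_j}=\gamma_j\cdot H_t$.

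Let $\mathfrak s=\{\eta\in\fg:\eta\cdot H_t=0\}$; then $\exp\mathfrak s$ fixes $H_t$. Write $\gamma_j=\exp\xi_j\exp\eta_j$, with $\eta_j\in\mathfrak s$ and with $\xi_j\to0$ in a fixed complement of $\mathfrak s$. At each point of $M$,
\[(t_j-t)\dot H_t=\xi_j\cdot H_t+o(|t_j-t|+|\xi_j|).\]
Normalizing and passing to a subsequence gives $c\dot H_t=\xi\cdot H_t$, with $(c,\xi)\ne0$ and $\xi$ in the complement. This forces $c\neq0$, so $\dot H_t\in\aut(H_t)$, a contradiction.
\end{proof}

\begin{proposition}\label{p:count}
Let $\Lambda\subset\R^a$ be definable, and let $\Lambda\ni\lambda\mapsto H_\lambda$ restrict to a family on every cell contained in $\Lambda$. Let $\fg_0\subset\fg$ be a subspace with $\fg_0\cdot H_\lambda=\aut(H_\lambda)$ for all $\lambda$. Suppose that there is a definable set $\cT\subset\Lambda\times\R^a\times\fg_0$ such that
\begin{equation}\label{e:T}
(\lambda,v,\xi)\in\cT\iff\partial_vH_\lambda=\xi\cdot H_\lambda
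\end{equation}
whenever $v$ is tangent at $\lambda$ to a cell in $\Lambda$. Then the locally rigid maps among the $H_\lambda$ lie in finitely many orbits. If $\Lambda$ and $\cT$ are semialgebraic, the number of these orbits is bounded in terms of their complexity.
\end{proposition}

\begin{proof}
Taking $v=0$ in \eqref{e:T} shows that $\dim\aut(H_\lambda)$ is a definable function. Partition $\Lambda$ into cells. Partition each cell $\Gamma$ again, according to the value of this function and according to whether $\partial_vH_\lambda\in\aut(H_\lambda)$ for all $v\in T_\lambda\Gamma$. By Lemma~\ref{l:mather}, each new cell that is open in $\Gamma$ either lies in one orbit or contains no locally rigid map. Repeat the procedure with the cells of lower dimension. It ends after at most $a+1$ rounds, and each round preserves bounded complexity.
\end{proof}

\subsection{Ultraproducts}

Fix a nonprincipal ultrafilter on $\N$. A statement holds for \emph{almost all} $\nu$ if it holds on a member of the ultrafilter. A sequence is \emph{bounded} if one constant bounds almost all of its terms. Let $k$ be the ultrapower of $\C$. It is an algebraically closed field with a conjugation, whose fixed field is real closed.

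Polynomials and varieties over $k$ are meant in the ordinary sense. Thus a polynomial $P$ over $k$ is represented by complex polynomials $P_\nu$ of bounded degree, and an algebraic set $V$ over $k$ by complex algebraic sets $V_\nu$ of bounded complexity. By \L o\'s's theorem, a first order statement about finitely many such objects holds over $k$ if and only if it holds for almost all $\nu$. We shall use the following principle.
\begin{itemize}
\item[(P)] Let $c_\nu:S_\nu\to\N\cup\{\infty\}$ be functions on nonempty sets. If $c_\nu(s_\nu)$ is bounded for every choice of $s_\nu\in S_\nu$, then $\sup c_\nu$ is bounded.
\end{itemize}
To see this, choose $s_\nu$ with $c_\nu(s_\nu)\ge\min(\nu,\sup c_\nu)$.

\section{The rational parametrization property}\label{sec:rational}

The aim of this section is the following substitute for Forstneri\v c's degree bound.

\begin{theorem}\label{t:rational}
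For all $N'$ and $d$ there is a constant $C$ with the following property. On every minimal CR manifold $M$ of codimension $d$ there is a tuple $F$ of at most $C$ elements of $\cH(M,\Sph)$ such that each $H\in\cH(M,\Sph)$ satisfies
\[q(F)H=p(F),\qquad q(F)\not\equiv0,\]
for some complex polynomials $p=(p_1,\dots,p_{N'})$ and $q$ of degree at most $C$.
\end{theorem}

Let $M_\nu$ be CR manifolds of codimension $d$, and let $x_\nu\in M_\nu$ be points of finite type. Let $\cF_\nu$ be the fraction field of the ring of complex Taylor series on $M_\nu$ at $x_\nu$. Let $\fX_\nu$ and $\fL_\nu$ be the $\cF_\nu$-spaces of derivations spanned by all vector fields and by the $(0,1)$ vector fields. Denote the ultraproducts by $\cF$, $\fX$ and $\fL$, and let $K\subset\cF$ be the subfield annihilated by $\fL$. Conjugation acts on $\cF$ and $\fX$, and the following hold.
\begin{itemize}
\item[(F1)] If $\sum u_j\bar u_j=0$ in $\cF$, then all $u_j$ vanish.
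\item[(F2)] $K\cap\bar K=k$.
\item[(F3)] $\fX$ is closed under brackets, and $\dim_\cF\fX/(\fL+\bar\fL)\le d$.
\item[(F4)] On any $s$ given elements of $\cF$, each $X\in\fX$ agrees with an $\cF$-linear combination of $s$ elements of $\fX$ which map $K$ into $K$.
\end{itemize}
It suffices to check these for each $\nu$. Properties (F1) and (F3) are clear, and (F2) follows from finite type. For (F4), choose holomorphic coordinates $(z,w)$ such that $dz,dw,d\bar z$ is a coframe of $M_\nu$. The vector fields of the dual frame commute, and those dual to $d\bar z$ span $\fL_\nu$. So every field of the frame preserves the kernel of $\fL_\nu$.

Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $\cF$. We write $B^\alg$ for the algebraic closure in $\Omega$ of a subfield $B$, and $\td$ for transcendence degree, taken over $k$ unless another field is indicated. Being fields of constants, $K$ and $\bar K$ are algebraically closed in $\cF$. The minimal polynomial over $\cF$ of an element of $K^\alg\cap\bar K^\alg$ therefore has coefficients in $K\cap\bar K$. Hence
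\begin{equation}\label{e:intersection}
K^\alg\cap\bar K^\alg=k.
\end{equation}

Let $\mathcal G$ be the group generated by $\Aut(\Omega/K^\alg)$ and $\Aut(\Omega/\bar K^\alg)$. The next lemma is a standard argument with fields of definition. It plays the role of the Segre set criterion for minimality \cite{BER96}.

\begin{lemma}\label{l:move}
For each finite tuple $a$ in $\Omega$ there is $\sigma\in\mathcal G$ such that $k(\sigma a)$ and $\cF$ are algebraically independent over $k$.
\end{lemma}

\begin{proof}
Choose $b\in\mathcal Ga$ with $e=\td(b/\cF)$ maximal, and let $B$ be $K^\alg$ or $\bar K^\alg$. Some automorphism of $\Omega$ over $B$ sends a transcendence basis of $B(b)/B$ to elements algebraically independent over $\cF$. By maximality, $\td(b/B)=e$.

The locus of $b$ over $\cF^\alg$ is contained in its locus over $B$. Both are absolutely irreducible of dimension $e$, so they coincide. The field of definition of this variety thus lies in both choices of $B$, and by \eqref{e:intersection} it lies in $k$. Hence $\td(b/k)=e$.
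\end{proof}

For a subfield $A\subset K$ finitely generated over $k$, put
\[\delta(A)=2\td A-\td(A\bar A).\]

\begin{proposition}\label{p:delta}
The function $\delta$ is nondecreasing, and $\delta(A)\le d$ for all $A$.
\end{proposition}

\begin{proof}
For a subfield $B\subset\cF$ containing $k$, let $dB$ be the $\cF$-span of $\{db:b\in B\}$ in the space of K\"ahler differentials of $\cF/k$. Its dimension is $\td B$, so $\delta(A)=\dim(dA\cap d\bar A)$. This proves the first claim.

Each $\omega\in dK\cap d\bar K$ defines a linear form on $\fX/(\fL+\bar\fL)$. By (F3), it suffices to show that
\[W=\{\omega\in dK\cap d\bar K:\omega(X)=0\text{ for all }X\in\fX\}\]
is zero.

Let $\omega=\sum a_j\,du_j\in W$, with $u_j\in K$, and let $X\in\fX$. Since $\sum a_jXu_j=0$, the Lie derivative has the two expressions
\[\mathcal L_X\omega=\sum\big((Xa_j)\,du_j+a_j\,d(Xu_j)\big)=\sum\big((Xa_j)\,du_j-(Xu_j)\,da_j\big).\]
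The first lies in $dK$ if $X$ preserves $K$. The second is $\cF$-linear in $X$ and involves only finitely many values of $X$. By (F4), $\mathcal L_X\omega\in dK$ for every $X\in\fX$. In the same way $\mathcal L_X\omega\in d\bar K$. Moreover $(\mathcal L_X\omega)(Y)=X(\omega(Y))-\omega([X,Y])=0$ for $Y\in\fX$. Thus $\mathcal L_XW\subset W$.

Expand the elements of $W$ in the differentials of a transcendence basis of $K/k$. For $X\in\fL$, the operator $\mathcal L_X$ acts by differentiating the coefficients. The space $W$ is spanned by its elements of minimal support with one coefficient equal to $1$. Applying $\mathcal L_X$ to such an element reduces its support and so gives zero. Its coefficients therefore lie in $K$.

It follows that the $\Omega$-span $W_\Omega$ of $W$, inside the differentials of $\Omega/k$, is invariant under $\Aut(\Omega/K^\alg)$. By symmetry it is invariant under $\mathcal G$. Now take $\omega=\sum a_j\,du_j\in W$, and choose $\sigma$ for the tuple $(u_j)$ by Lemma~\ref{l:move}. Then $\sigma\omega$ lies in the $\Omega$-span of the $d(\sigma u_j)$. Being in $W_\Omega$, it also lies in the $\Omega$-span of $d\cF$. These spans meet only in zero, so $\omega=0$.
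\end{proof}

We record a consequence of the definition of $\delta$. If $h$ is a finite tuple in $K$, then
\begin{equation}\label{e:double}
\delta(A(h))=\delta(A)\quad\Longrightarrow\quad\td(h,\bar h/A\bar A)=2\td(h/A).
\end{equation}

\begin{proposition}\label{p:fg}
The components of all $h\in K^{N'}$ with $\sum h_j\bar h_j=1$ lie in one finitely generated extension of $k$.
\end{proposition}

\begin{proof}
Choose $A$ with $\delta(A)$ maximal, and let $h$ be as in the statement.

We first show that $h$ is algebraic over $A$. Otherwise let $t=(t_1,\dots,t_e)$ be a transcendence basis of $B=A(h)$ over $A$, chosen among the $h_j$. By \eqref{e:double}, $(t,\bar t)$ is a transcendence basis of $B\bar B$ over $A\bar A$. The derivation $\partial=\partial/\partial t_1$ preserves $B$ and kills $\bar B$. Applying it and its conjugate to $\sum h_j\bar h_j=1$ gives $\sum\partial h_j\,\overline{\partial h_j}=0$. Since $\partial t_1=1$, this contradicts (F1).

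Next we use an algebraic form of the double reflection of \cite{Fo,Za}. Let $\mathcal E$ be the algebraic closure of $A\bar A$ in $\cF$, and let $\mathfrak D$ be the space of derivations of $A\bar A$ over $A$. They extend uniquely to $\mathcal E$ and preserve every field between $A\bar A$ and $\mathcal E$. Their common kernel is $A^\alg\cap\mathcal E$. Put $\hat h=(1,h)$ and
\begin{equation}\label{e:beta}
\beta(u,v)=-u_0v_0+u_1v_1+\dots+u_{N'}v_{N'}.
\end{equation}
Let $U\subset\mathcal E^{N'+1}$ be spanned by $(1,\bar h)$ and its iterated $\mathfrak D$-derivatives, and let $c$ be the tuple of entries of the reduced row echelon basis of $U$. Then $c$ lies in $A\bar A(\bar h)$. Since $U$ is $\mathfrak D$-stable, $\mathfrak D$ kills $c$, so $c$ is algebraic over $A$.

As $\mathfrak D$ kills $h$, we have $\hat h\in\bar U\cap U^\perp$, where $\perp$ refers to $\beta$. Every $v$ in this intersection satisfies $\beta(v,\bar v)=0$. By (F1), such a $v$ vanishes if $v_0=0$. The intersection is therefore the line spanned by $\hat h$, and $h$ lies in $k(c,\bar c)$. So the field $A_h=A(h,c)$ is algebraic over $A$ and satisfies $A_h\subset A\bar A_h$.

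Let $E$ be the compositum of all the fields $A_h$. It is algebraic over $A$, and
\[E\subset A\bar E,\qquad\bar E\subset\bar AE.\]
Call two subfields of $\Omega$ equivalent if each lies in a finitely generated extension of the other. Then $E$ and $\bar E$ are equivalent. Since $E\subset K^\alg$ and $\bar E\subset\bar K^\alg$, their class is fixed by $\mathcal G$.

Apply Lemma~\ref{l:move} to generators of $A$. We get $\sigma$ such that $\sigma E$ and $E$ are algebraically independent over $k$, and hence linearly disjoint, because $k$ is algebraically closed. They are also equivalent. So $E\subset E_0\cdot\sigma E$ for some subfield $E_0\subset E$ finitely generated over $k$. Linear disjointness gives $E=E_0$.
\end{proof}

We return to actual maps. Assume that the $M_\nu$ are minimal. Let $\mathbf O$ and $\mathbf H\subset\mathbf O^{N'}$ be the ultraproducts of the $\cO(M_\nu)$ and of the $\cH(M_\nu,\Sph)$. By (M1), $\mathbf O$ is an integral domain containing $k$. Let $\mathbf E$ be the subfield of its fraction field generated over $k$ by the components of the elements of $\mathbf H$.

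Suppose we are given countably many elements of $\mathbf O$ and nonempty open sets $U_\nu\subset M_\nu$. By (M2) we can choose points $x_\nu\in U_\nu$ of finite type that satisfy Lemma~\ref{l:generic} for representatives of these elements. By (M1), Taylor expansion at the $x_\nu$ then embeds the field which the elements generate over $k$ into $K$. We call this a \emph{Taylor embedding in} $(U_\nu)$.

\begin{corollary}\label{c:fg}
The field $\mathbf E$ is finitely generated over $k$.
\end{corollary}

\begin{proof}
Otherwise there are $H^1,H^2,\ldots\in\mathbf H$ such that the fields $k(H^1,\dots,H^j)$ increase strictly. By Proposition~\ref{p:fg}, a Taylor embedding places their union in a finitely generated extension of $k$. This is impossible, since subextensions of finitely generated field extensions are finitely generated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rational}]
Suppose that for each $\nu$ the statement fails for some $M_\nu$ with $C=\nu$. Write $\mathbf E=k(F)$, where $F$ is a tuple of $r$ elements of $\mathbf H$. For $\nu\ge r$ choose $H_\nu\in\cH(M_\nu,\Sph)$ which is not a rational function of $F_\nu$ of degree at most $\nu$. The class of $(H_\nu)$ has components in $k(F)$, a contradiction.
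\end{proof}

\section{Uniform finiteness for maps into spheres}\label{sec:spheres}

To pass from Theorem~\ref{t:rational} to Theorem~\ref{t:sphere} we have to control the zeros of the denominators, and to decide which rational expressions give maps of class $C^\kappa$. For the first purpose we need a version, for normal varieties, of the theorem of Cima and Suffridge \cite{CS} that a rational map between spheres has no singularities on the sphere. We write $\bar V$ for the conjugate of a variety $V$ over $k$.

\begin{lemma}\label{l:regular}
Let $V$ be an irreducible normal variety over $k$, let $v\in V$, and let $\rho$ be a regular function on $V\times\bar V$ with $\rho(v,\cdot)\not\equiv0$ and $\rho(\cdot,\bar v)\not\equiv0$. Let $\cD$ be an irreducible component of $\{\rho=0\}$ through $(v,\bar v)$. Suppose that $R\in k(V)^{N'}$ satisfies $\sum R_j(z)\bar R_j(\zeta)=1$ for generic $(z,\zeta)\in\cD$. Then $R$ is regular at $v$, and $\|R(v)\|^2=1$.
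\end{lemma}

\begin{proof}
We use Chevalley's criterion \cite[14.4.4]{EGA}: a dominant morphism $Y'\to Y$ of irreducible varieties is universally open if $Y$ is normal and all fibers have dimension at most $\dim Y'-\dim Y$.

Let $n=\dim V$, so that $\dim\cD=2n-1$. After shrinking $V$ around $v$, the function $\rho$ vanishes identically on no fiber of either projection of $V\times\bar V$. Let $\hat V\subset V\times\mathbb P^{N'}$ be the closure of the graph of $R$, with its proper birational projection $\varpi:\hat V\to V$.

The fibers of $\cD\to V$ have dimension at most $n-1$, so this map is dominant and universally open. Hence $\cD_1=(\varpi\times\id)^{-1}(\cD)$ projects openly to $\hat V$. The part of $\cD_1$ over the set where $\varpi$ is an isomorphism is therefore dense. So $\cD_1$ is irreducible and birational to $\cD$. The fibers of $\cD_1\to\bar V$ are proper closed subsets of $\hat V$, and we can repeat the argument. Thus the full preimage $\cD_2=(\varpi\times\bar\varpi)^{-1}(\cD)$ is irreducible and birational to $\cD$.

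The form \eqref{e:beta}, in the homogeneous coordinates of the two projective factors, vanishes generically on $\cD_2$ and hence on all of it. In particular $\beta(u,\bar u')=0$ for all $[u],[u']\in\varpi^{-1}(v)$. Taking $u=u'$ shows that $u_0\neq0$. With $u_0=u_0'=1$ we get $\sum|u_j-u'_j|^2=0$. So the fiber is a single point, which lies on the sphere. By Zariski's main theorem, $\varpi$ is an isomorphism over a neighborhood of $v$.
\end{proof}

For the rest of this section, $M_\nu$ is a sequence of minimal hypersurfaces with groups $G_\nu$, and each $M_\nu$ has a nonconstant map $f_\nu\in\cH(M_\nu,\Sph)$. Statements involving $\nu$ are meant for almost all $\nu$.

By Corollary~\ref{c:fg}, $\mathbf E=k(F)$, where $F\in\mathbf O^m$ is a tuple of elements of $\mathbf H$. We take the first of these elements to be $f=[f_\nu]$. Write the integral closure of $k[F]$ in $\mathbf E$ as $k[\tilde F]$, with
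\[\tilde F=\big(F,\ a(F)/b(F)\big)\]
for a tuple of polynomials $a$ and a polynomial $b$. The locus $V$ of $\tilde F$ over $k$ is an irreducible normal affine variety, and the coordinate projection $\pi:V\to k^m$ is finite. The integral equations pass to the representatives, so $\pi:V_\nu\to\C^m$ is finite as well. The map $\tilde F_\nu$ is defined on the dense open set $M_\nu^0=\{b_\nu(F_\nu)\ne0\}$ and takes values in $V_\nu$.

On $V\times\bar V$ consider $\rho(z,\zeta)=1-\sum_{j\le N'}z_j\zeta_j$. If $\rho(v,\bar v)=0$, then neither $\rho(\cdot,\bar v)$ nor $\rho(v,\cdot)$ vanishes identically. Otherwise $f_\nu$ would take values in a complex tangent hyperplane of $\Sph$, and would be constant. In particular $\rho\not\equiv0$.

Call an irreducible component $\cD$ of $\{\rho=0\}$ \emph{active} if $(\tilde F_\nu,\overline{\tilde F_\nu})$ maps a nonempty open subset of $M_\nu^0$ into $\cD_\nu$. Put
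\[\Sigma=\{v\in V:(v,\bar v)\text{ lies on an active component}\}.\]
The preimages of the finitely many $\cD_\nu$ are closed in $M_\nu^0$ and cover it, and those of the inactive components are nowhere dense. Therefore
\begin{equation}\label{e:Sigma}
\tilde F_\nu(M_\nu^0)\subset\Sigma_\nu.
\end{equation}

\begin{lemma}\label{l:model}
Every $H\in\mathbf H$ equals $R(\tilde F)$ for some $R\in k(V)^{N'}$ which is regular at all points of $\Sigma$ and satisfies $\|R\|^2=1$ there.
\end{lemma}

\begin{proof}
A rational map $R$ with $H=R(\tilde F)$ exists because $\mathbf E=k(V)$. Let $\cD$ be active, and let $U_\nu$ be open sets mapped into $\cD_\nu$. Regard $\mathbf E$ as a subfield of $K$ by a Taylor embedding in $(U_\nu)$, chosen for the components of $F$ and $H$. Then $(\tilde F,\overline{\tilde F})$ is a point of $\cD$ with coordinates in $\cF$.

By Proposition~\ref{p:delta} with $d=1$, the transcendence degree of this point is at least $2\dim V-1=\dim\cD$. So it is a generic point of $\cD$. The identity $\sum H_j\bar H_j=1$ shows that the hypothesis of Lemma~\ref{l:regular} holds on $\cD$, and that lemma applies at every $v$ with $(v,\bar v)\in\cD$.
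\end{proof}

\begin{definition}
Given $\ell\in\N$, let $\Lambda_\nu^+$ be the set of tuples $\lambda=(p_i,q_i)_{i\le\ell}$ of complex polynomials of degree at most $\ell$ on the ambient space of $V_\nu$, with $p_i$ valued in $\C^{N'}$, such that
\[q_ip_j=q_jp_i\ \text{ on }V_\nu,\qquad\sum_i|q_i|^2>0\ \text{ on }\Sigma_\nu,\qquad\|p_i\|^2=|q_i|^2\ \text{ on }\Sigma_\nu.\]
The quotients $p_i/q_i$ define a regular map $R_\lambda$ on a neighborhood of $\Sigma_\nu$ in $V_\nu$. Let $\Lambda_\nu\subset\Lambda_\nu^+$ consist of those $\lambda$ for which $R_\lambda\circ\tilde F_\nu$ extends to a $C^\kappa$ map $H_\lambda$ on $M_\nu$.
\end{definition}

The sets $\Lambda^+_\nu$ are semialgebraic of bounded complexity, and $H_\lambda\in\cH(M_\nu,\Sph)$ for $\lambda\in\Lambda_\nu$. If $R$ is as in Lemma~\ref{l:model}, generators $q_i$ of its ideal of denominators, together with $p_i=q_iR$, give such a tuple over $k$ for some $\ell$. Apply (P) to the least $\ell$ needed to represent a map. It follows that we can fix one $\ell$ for which
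\begin{equation}\label{e:onto}
\cH(M_\nu,\Sph)=\{H_\lambda:\lambda\in\Lambda_\nu\}.
\end{equation}

The map $\tilde F_\nu$ need not extend smoothly to $M_\nu$, so $\Lambda_\nu$ may be smaller than $\Lambda_\nu^+$. The next two lemmas deal with this. Both use the following consequence of \eqref{e:Sigma} and the properness of $\pi$.
\begin{itemize}
\item[($*$)] If $x\in M_\nu$, then $\tilde F_\nu$ sends the points of $M_\nu^0$ close to $x$ into any given neighborhood of the finite set $\Sigma_\nu\cap\pi^{-1}(F_\nu(x))$.
\end{itemize}

\begin{lemma}\label{l:semialgebraic}
The sets $\Lambda_\nu$ are semialgebraic of bounded complexity.
\end{lemma}

\begin{proof}
The ultraproducts $\boldsymbol\Lambda\subset\boldsymbol\Lambda^+$ are subsets of an affine space over $k$. Let $Z$ be the Zariski closure of $\boldsymbol\Lambda$. We claim that $\boldsymbol\Lambda=\boldsymbol\Lambda^+\cap Z$. This gives $\Lambda_\nu=\Lambda_\nu^+\cap Z_\nu$ and proves the lemma.

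Let $\lambda\in\boldsymbol\Lambda^+\cap Z$, and let $x_\nu\in M_\nu$ be arbitrary points. It suffices to show that $R_{\lambda_\nu}\circ\tilde F_\nu$ has a $C^\kappa$ extension near $x_\nu$. Put $z=[F_\nu(x_\nu)]\in k^m$ and $Y=\Sigma\cap\pi^{-1}(z)$. Let $(\cA,\fm)$ be the henselization of the local ring of $k^m$ at $z$, and let $\cB$ be the product of the henselized local rings of $V$ at the points of $Y$. Since $\pi$ is finite, $\cB$ is a direct factor of the base change of $k[V]$ to $\cA$, and is a finite $\cA$-module. Let $\cN\subset\cB$ be the submodule generated by the components of all $R_\mu$ with $\mu\in\boldsymbol\Lambda$.

For each $y\in Y$ choose $i(y)$ such that the polynomial $q_{i(y)}$ of $\lambda$ does not vanish at $y$. Let $O$ be the Zariski open set of tuples $\mu$ with the same property. For $\mu\in O$, a fixed component of $(p_{i(y)}/q_{i(y)})_{y\in Y}$ defines an element $u_\mu\in\cB$. Its class in the finite dimensional space $\cB/(\cN+\fm^j\cB)$ is a regular function of $\mu\in O$. This function vanishes on $\boldsymbol\Lambda\cap O$, and hence at $\lambda$. As $j$ is arbitrary, Krull's intersection theorem gives $u_\lambda\in\cN$. Thus
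\begin{equation}\label{e:module}
u_\lambda=c_1u_1+\dots+c_su_s\quad\text{in }\cB,
\end{equation}
where $c_l\in\cA$ and each $u_l$ is a component of some $R_\mu$, $\mu\in\boldsymbol\Lambda$.

The $c_l$ are regular functions on one \'etale neighborhood $(U,z')$ of $z$. For a suitable such neighborhood, \eqref{e:module} holds in the local rings of $U\times_{k^m}V$ at the points $(z',y)$, $y\in Y$. All this is expressed by finitely many polynomial identities and nonvanishing conditions, so it holds for the representatives. By the implicit function theorem, the $c_l$ give holomorphic germs $c_{l,\nu}$ at $F_\nu(x_\nu)$, and \eqref{e:module} holds on $V_\nu$ near $\Sigma_\nu\cap\pi^{-1}(F_\nu(x_\nu))$.

By ($*$), the chosen component of $R_{\lambda_\nu}\circ\tilde F_\nu$ equals $\sum_l c_{l,\nu}(F_\nu)\,(u_{l,\nu}\circ\tilde F_\nu)$ near $x_\nu$. Every term of this sum has a $C^\kappa$ extension.
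\end{proof}

From now on we omit the index $\nu$. The word \emph{bounded} keeps its meaning.

\begin{lemma}\label{l:family}
For every cell $\Gamma\subset\Lambda$, the maps $(H_\lambda)_{\lambda\in\Gamma}$ form a family.
\end{lemma}

\begin{proof}
Let $\lambda(t)$, with $t\in\R^e$ near $0$, be an analytic parametrization of part of $\Gamma$. Fix $x\in M$, and put $z=F(x)$ and $Y=\Sigma\cap\pi^{-1}(z)$. This time let $(\cA,\fm)$ and $\cA'$ be the rings of holomorphic germs on $(\C^m,z)$ and $(\C^m\times\C^e,(z,0))$. Let $\cB$ and $\cB'$ be the rings of holomorphic germs on $V$ along $Y$ and on $V\times\C^e$ along $Y\times\{0\}$. They are finite modules over $\cA$ and $\cA'$. Let $\cN\subset\cB$ be the $\cA$-submodule generated by the components of all $R_\mu$, $\mu\in\Lambda$.

Extending the coefficients of $\lambda(t)$ to complex $t$, we may regard a component of $R_{\lambda(t)}$ as an element $u=\sum u_\alpha t^\alpha$ of $\cB'$. The class of $u(\cdot,t)$ in $\cB/(\cN+\fm^j\cB)$ is holomorphic in $t$ and vanishes for real $t$. By Krull's theorem, every $u_\alpha$ lies in $\cN$. Hence $u\in\cA'\cN+(t)^j\cB'$ for all $j$, and a second application of Krull's theorem gives $u\in\cA'\cN$.

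By ($*$), near $(x,0)$ each component of $H_{\lambda(t)}$ is a finite sum $\sum c_l(F,t)h_l$, with $c_l$ holomorphic and $h_l\in\cO(M)$. It is therefore of class $C^\kappa$ in both variables.
\end{proof}

\begin{lemma}\label{l:T}
There are a subspace $\fg_0\subset\fg$ and a semialgebraic set $\cT$ of bounded complexity which satisfy the hypotheses of Proposition~\ref{p:count} for $\Lambda$.
\end{lemma}

\begin{proof}
Let $\cP_j\subset\cO(M)$ be the space of polynomials in $F$ of degree at most $j$. By \eqref{e:onto} there is a bounded $j$ such that every component of every map in $\cH(M,\Sph)$ is a quotient of two elements of $\cP_j$.

Let $u$ be a component of $F$, and let $X\in\fg_1$, with flow $\varphi_t$. Then $u\circ\varphi_t$ is such a quotient. So there are $q_t\in\cP_j$, of norm one in a fixed norm, with
\[q_t\,\frac{u\circ\varphi_t-u}{t}\in\cP_{j+1}.\]
A finite dimensional space of functions is closed under pointwise limits. Letting $t\to0$ along a suitable sequence, we find $q\,Xu\in\cP_{j+1}$ for some nonzero $q\in\cP_j$.

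The semialgebraic set $\{(w,p,q)\in\fg_1u\times\cP_{j+1}\times\cP_j:qw=p,\ q\ne0\}$ thus projects onto the space $\fg_1u$. By (M1), it projects injectively to the pairs $(p,q)$. Hence $\dim\fg_1u$ is bounded. An element of $\fg_1$ which kills $F$ kills all maps in $\cH(M,\Sph)$, and $\fg_2$ acts through the quadratic vector fields of $\mathfrak{su}(N',1)$. So we can choose $\fg_0$ of bounded dimension. For $(X,X')$ in a basis of $\fg_0$, the derivative $X\tilde F$ is a rational function of $F$ of bounded degree.

For $\lambda=(p_i,q_i)$ take the first $i$ with $q_i(\tilde F)\not\equiv0$. For $v=(\dot p_i,\dot q_i)$ and $\xi=(X,X')$, the equation $\partial_vH_\lambda=\xi\cdot H_\lambda$ is equivalent, by (M1), to
\[\frac{\dot p_iq_i-p_i\dot q_i}{q_i^2}(\tilde F)=X'\Big(\frac{p_i}{q_i}(\tilde F)\Big)-d\Big(\frac{p_i}{q_i}\Big)_{\tilde F}(X\tilde F).\]
After clearing denominators, this says that a polynomial of bounded degree vanishes on $\tilde F(M^0)$. That is a linear condition on its coefficients, and the coefficients are polynomials of bounded degree in $(\lambda,v,\xi)$. The choice of $i$ is governed by linear conditions too. This defines $\cT$.
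\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sphere}]
If all maps $M\to\Sph$ are constant, (a) is empty, and (b) follows from Proposition~\ref{p:count} with $\Lambda=\Sph$. So if the theorem were false, there would be a sequence $(M_\nu,G_\nu)$ as above for which the conclusion fails with $C=\nu$.

By \eqref{e:onto} and Lemma~\ref{l:semialgebraic}, the maps are parametrized by semialgebraic sets $\Lambda_\nu$ of bounded complexity. The map $H_\lambda$ is constant if and only if, for some $c\in\C^{N'}$, all the polynomials $p_i-cq_i$ vanish on $\tilde F_\nu(M_\nu^0)$. This condition also has bounded complexity. The parameters of the nonconstant maps therefore form boundedly many cells of bounded dimension, and by Lemma~\ref{l:family} each cell gives a family. By Lemma~\ref{l:T} and Proposition~\ref{p:count}, the number of orbits of locally rigid maps is bounded. This contradicts the choice of the sequence.
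\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:domains}]
We may assume that there is one such map $f$. Then $D$ is pseudoconvex, so $M=\partial D$ is connected. By the Hartogs--Bochner theorem and the maximum principle, the maps in question are the extensions of the nonconstant elements of $\cH(M,\Sph)$, and families extend to homotopies.

It remains to check (M1) and (M2). The first follows from holomorphic extension and boundary uniqueness. If the second failed, an open part of $M$ would be Levi-flat, and $f$ would be constant on its leaves. The $2\times2$ minors of the complex Jacobian of $f$ would vanish there, and hence on $D$. This is impossible, because $f$ has finite fibers.
\end{proof}

\section{Maps into real-algebraic manifolds}\label{sec:algebraic}

In this section $\kappa=\omega$, and $M$, $M'=\{\rho'(Z',\bar Z')=0\}$ and $G$ are as in Theorem~\ref{t:algebraic}. The following is a global version of the holomorphic deformations studied by Mir \cite{Mir}.

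\begin{definition}
A nonconstant $H\in\cH(M,M')$ is \emph{flexible} if there is a real-analytic map $\Psi:M\times\{\tau\in\C:|\tau|<\varepsilon\}\to M'$, CR in the first variable and holomorphic in $\tau$, with $\Psi(\cdot,0)=H$ and $\partial_\tau\Psi(\cdot,0)\not\equiv0$.
\end{definition}

\begin{lemma}\label{l:flexible}
If $H$ is flexible, then $M'$ contains a complex curve and $H$ is not locally rigid.
\end{lemma}

\begin{proof}
The first claim is clear. Let $u$ be a nonconstant component of $H$, and take $J>\dim G$. For small $t\in\R^J$ consider the family $H_t=\Psi(\cdot,\sum_{j=1}^Jt_ju^j)$. Its $J$ partial derivatives are linearly independent at $t=0$, and hence near $0$. The function $\dim\aut(H_t)$ is locally constant on a dense open set of parameters. By Lemma~\ref{l:mather}(ii), no $H_t$ with $t$ small and in that set is locally rigid. The locally rigid maps form an open set, so $H$ is not among them.
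\end{proof}

\begin{proposition}\label{p:dichotomy}
There are a finite tuple $F$ in $\cO(M)$ and an integer $\ell$ such that every $H\in\cH(M,M')$ is either flexible or satisfies equations
\begin{equation}\label{e:algebraic}
P_j(F,H_j)=0,\qquad P_j(F,\cdot)\not\equiv0,\qquad j=1,\dots,N',
\end{equation}
with complex polynomials $P_j$ of degree at most $\ell$.
\end{proposition}

\begin{proof}
We use Section~\ref{sec:rational} with $M_\nu=M$ and one fixed point of finite type. Taylor expansion at that point embeds the whole ultrapower of the ring of real-analytic functions into $\cF$, and it embeds $\mathbf O$ into $K$. By Proposition~\ref{p:delta} we can choose a finite tuple $F$ in $\mathbf O$ for which $\delta(k(F))$ is maximal. Put $A=k(F)$.

Let $H=[H_\nu]$ with $H_\nu\in\cH(M,M')$, and let $e=\td(H/A)$. If $e=0$, the $H_\nu$ satisfy equations \eqref{e:algebraic} of bounded degree over $F_\nu$. We shall show that if $e>0$, then almost all $H_\nu$ are flexible. The proposition then follows, with one of the $F_\nu$ as the tuple, by applying (P) to the function which is $0$ on flexible maps and is the least possible $\ell$ on the others.

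Suppose that $e>0$, and put $s=N'-e$. Order the coordinates so that $H''=(H_{s+1},\dots,H_{N'})$ is a transcendence basis of $A(H)/A$. For $j\le s$, clear the denominators in the minimal polynomial of $H_j$ over $A(H'')$. This gives polynomials $Q_j(Z'_j,Z'_{s+1},\dots,Z'_{N'})$ over $k[F]$ with
\[Q_j(H)=0,\qquad\Delta_j:=\frac{\partial Q_j}{\partial Z_j'}(H)\neq0.\]
By \eqref{e:double}, the prime ideal $\mathfrak q\subset A\bar A[Z',\zeta']$ of the point $(H,\bar H)$ has height $2s$. It contains the $2s$ polynomials $Q_j(Z')$ and $\bar Q_j(\zeta')$, whose differentials at that point are independent. So they generate the maximal ideal of the regular local ring at $\mathfrak q$. Since $\rho'\in\mathfrak q$, there is an identity
\begin{equation}\label{e:ideal}
b\rho'=\sum_{j\le s}(a_jQ_j+a_j'\bar Q_j),\qquad b(H,\bar H)\ne0,
\end{equation}
with $a_j,a_j',b\in k[F,\bar F][Z',\zeta']$. These relations hold for almost all $\nu$, with real-analytic functions on $M$ as coefficients. Fix such a $\nu$ and omit it.

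We deform $H$ as in Tougeron's implicit function theorem \cite{To}. Put $\Delta=\prod_j\Delta_j\not\equiv0$ and
\[\Psi_j=H_j+\Delta_jy_j\ \ (j\le s),\qquad\Psi_{s+1}=H_{s+1}+\Delta^2\tau,\qquad\Psi_j=H_j\ \ (j>s+1).\]
Taylor's formula gives $Q_j(\Psi)=\Delta_j^2(y_j+\tau\alpha_j+y_j^2\gamma_j)$, where $\alpha_j$ and $\gamma_j$ are polynomials in $(y_j,\tau)$ over $\cO(M)$. Since $M$ is compact, the equations $y_j+\tau\alpha_j+y_j^2\gamma_j=0$ have real-analytic solutions $y_j(x,\tau)$ for $x\in M$ and $|\tau|<\varepsilon$. They vanish at $\tau=0$, and are CR in $x$ and holomorphic in $\tau$.

By \eqref{e:ideal}, $b(\Psi,\bar\Psi)\rho'(\Psi,\bar\Psi)=0$. The first factor is not identically zero, so the second vanishes by analyticity. Finally, $H$ is nonconstant for almost all $\nu$ because $e>0$. Hence $H$ is flexible.
\end{proof}

\begin{proposition}\label{p:definable}
Given $F$ and $\ell$, the maps in $\cH(M,M')$ which satisfy \eqref{e:algebraic} are covered by finitely many families $(H_\lambda)_{\lambda\in\Gamma}$ for which $\Gamma$ is a cell and $(\lambda,x)\mapsto H_\lambda(x)$ is definable.
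\end{proposition}

\begin{proof}
For a tuple $P=(P_j)$ as in \eqref{e:algebraic}, let $M_P$ be the dense open set of points $x$ at which none of the polynomials $P_j(F(x),\cdot)$ is zero. Take a cylindrical partition into cells of the definable set
\[\{(P,x,Z'):x\in M_P,\ P_j(F(x),Z_j')=0\text{ for all }j\}.\]
Its fibers over $(P,x)$ are finite. So for fixed $P$ it consists of finitely many disjoint graphs of continuous maps over each cell of a partition of $M_P$. Over each of these connected cells, a continuous solution $H$ follows one of the graphs. Thus $H$ is determined by $P$ and by a subset of a fixed finite set of cells, and its graph is the closure of the corresponding union.

By Tamm's theorem, the condition that such a closure be the graph of an element of $\cH(M,M')$ is definable. We obtain a definable set $\Lambda$ and a definable map $h(\lambda,x)=H_\lambda(x)$ such that all $H_\lambda$ lie in $\cH(M,M')$ and all the required maps occur.

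It remains to arrange that $h$ is analytic in both variables. Let $\Gamma\subset\Lambda$ be a cell. The set of $\lambda\in\Gamma$ such that $h|_{\Gamma\times M}$ fails to be analytic at some point of $\{\lambda\}\times M$ is definable. By induction on the dimension, it suffices to show that this set has empty interior.

Every nonempty open subset of $\Gamma$ contains a nonempty open set $\Gamma'$ such that $h$ is analytic on $\Gamma'\times U$, for some nonempty open $U\subset M$. Let $T_j$ be a decreasing basis of connected neighborhoods of $M$ in a complexification of the real-analytic manifold $M$. Consider the set of $\lambda\in\Gamma'$ for which $H_\lambda$ extends holomorphically to $T_j$ with norm at most $j$. It is closed, by Montel's theorem and the identity principle. By Baire's theorem, one of these sets contains a nonempty open set $\Gamma''$.

We now use the cross theorem of Bernstein and Siciak (see \cite{JP}) in the following form. Let $\Pi$ be a polydisc with real center, let $\Pi_\R$ be its set of real points, and let $B_1\subset B_2$ be complex balls. Then a separately holomorphic function on $(\Pi_\R\times B_2)\cup(\Pi\times B_1)$ extends holomorphically to a neighborhood of $\Pi_\R\times B_2$.

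Fix $\lambda\in\Gamma''$. The set of $x\in M$ such that $h$ is analytic near $(\lambda,x)$ is open and nonempty. It is also closed: apply the cross theorem with $B_2\subset T_j$ a coordinate ball around a limit point, and with $B_1$ a small ball around a nearby point of the set. So the set is all of $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:algebraic}]
By Proposition~\ref{p:dichotomy} and Lemma~\ref{l:flexible}, the finitely many families of Proposition~\ref{p:definable} contain all locally rigid maps. If $M'$ contains no complex curve, they contain all maps, which proves (b). The vector fields generating the actions on $M$ and $M'$ are definable. Hence, for each of the families, the relation \eqref{e:T} with $\fg_0=\fg$ is definable. Proposition~\ref{p:count} gives (a).
\end{proof}

\section{Examples}\label{sec:examples}

We show that the hypotheses on the target and on the codimension cannot simply be dropped. In all the examples $\kappa=\omega$ and $G=\Aut(M)\times\Aut(M')$.

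\begin{example}
There is no uniform bound for the target $M'=\{|z|^2+|w|^4=1\}\subset\C^2$. Take $r\ge3$ points $a_1,\dots,a_r$ of the unit disc whose mutual Poincar\'e distances are positive and pairwise different. Put
\[M_r=\Big\{(z,w,u)\in S^3\times\C^r:u_j^2=\frac{w-a_j}{1-\bar a_jw}\text{ for }j=1,\dots,r\Big\}.\]
This is a compact connected minimal hypersurface in a complex surface. The projection $\pr:M_r\to S^3$ is branched over the lines $w=a_j$. The maps
\[H^j=\Big(\frac{\sqrt{1-|a_j|^2}\,z}{1-\bar a_jw},\ u_j\Big)\]
send $M_r$ into $M'$.

Let $H=(g,h):M_r\to M'$ be any nonconstant CR map. By the theorem of Poincar\'e and Alexander, $(g,h^2)=\psi\circ\pr$ for some $\psi\in\Aut(S^3)$. The complex line $\{\psi_2=0\}$ meets $S^3$ in a circle, and $\psi_2\circ\pr$ is a square. So this line is $\{w=a_j\}$ for some $j$. The automorphisms of $S^3$ which preserve $\{w=0\}$ lift to $M'$, and therefore $H\in\Aut(M')\cdot H^j$.

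The function $h$ vanishes exactly over the line $\{w=a_j\}$, so the index $j$ is locally constant in $H$. Hence each $H^j$ is locally rigid, and no two of them lie in one family of nonconstant maps. An automorphism of $M_r$ descends to an automorphism of the ball which permutes the branch lines and preserves their mutual distances. It therefore fixes each line. So the $H^j$ lie in $r$ different orbits.
\end{example}

\begin{example}
Theorem~\ref{t:algebraic} fails for compact real-analytic targets. Let $\mathbb H=\{\operatorname{Im}w=|z|^2\}\subset\C^2$, and let $L$ be the group of maps
\[(z,w)\mapsto(z+a,\ w+2i\bar az+i|a|^2+s),\qquad a\in\Z[i],\ s\in\Z.\]
The quotient $M=L\backslash\mathbb H$ is the circle bundle of a negative line bundle over an elliptic curve. Theta functions embed it as a compact real-analytic CR submanifold $M'$ of some $\C^{N'}$. For integers $j\ge1$, the dilation $\delta_j(z,w)=(jz,j^2w)$ induces a covering $H^j:M\to M'$ of degree $j^4$. These maps are pairwise inequivalent and pairwise nonhomotopic.

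A CR map close to $H^j$ is a covering homotopic to $H^j$. It lifts to a CR automorphism $\sigma$ of $\mathbb H$ which induces the same endomorphism of $L$ as $\delta_j$. Then $\delta_j^{-1}\circ\sigma$ commutes with $L$ and descends to an automorphism of $M$. So every $H^j$ is locally rigid.
\end{example}

\begin{example}
The product $(S^3)^d$ is a minimal CR manifold of codimension $d$, and its $d$ projections onto $S^3$ are pairwise nonhomotopic. Thus the bound of Theorem~\ref{t:sphere}(a) cannot hold for sources of all codimensions at once.
\end{example}

\end{document}
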